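\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{majthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{kam}{KAM Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\inte}{int}

\title[Genericity of invariant pseudo-circles]{Loss of twist generically creates invariant pseudo-circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $C^\infty$-generic Hamiltonian with two degrees of freedom, close to an isoenergetically degenerate integrable one, has uncountably many minimal sets which are limits of primary KAM tori and meet a Poincar\'e section in a pseudo-circle. With more degrees of freedom the same happens when quasi-convexity fails, the section being a pseudo-circle times a torus. On any symplectic manifold of dimension at least four, minimal sets with such sections accumulate on every KAM torus and every local extremum of a generic Hamiltonian. The proof rests on a dichotomy: a small perturbation can make the flow periodic around a KAM torus, within its energy level, if and only if the torsion of the torus is not definite.
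\end{abstract}
\maketitle

\section{Introduction}

Near an isoenergetically non-degenerate integrable Hamiltonian with two degrees of freedom, Birkhoff's theorem forces the primary KAM tori, and all their limits, to be Lipschitz graphs. Kaloshin, Koval and Pan \cite{KKP} showed that this fails at an isoenergetic degeneracy. There a cusp-generic analytic perturbation has \emph{meanders}, that is, invariant tori which are not graphs. After an exponentially small correction it has nested meanders of all orders, and their limit meets a section in a topological curve.

How wild can a limit of KAM tori be in a typical system? We prove that in the smooth category its section need not contain a single arc.

A continuum is \emph{hereditarily indecomposable} if any two of its subcontinua are disjoint or nested. Such a continuum contains no arc. The \emph{pseudo-circle} $\cP$ is the planar, hereditarily indecomposable continuum which is circle-like and not chainable. It was constructed by Bing \cite{Bi51} and is unique up to homeomorphism \cite{Fe}.

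Let $M$ be a symplectic manifold of dimension $2n\ge4$. We give $C^\infty(M)$ the topology of uniform convergence of all derivatives on compact sets, and \emph{generic} means in a residual subset. A \emph{KAM torus} of $H\in C^\infty(M)$ is a smooth invariant Lagrangian torus on which the flow is smoothly conjugate to a Diophantine linear flow. We call a compact invariant set $\Lambda$ a \textbf{pseudo-torus} if:
\begin{itemize}
\item the flow on $\Lambda$ is minimal and uniquely ergodic,
\item there is a smooth hypersurface $S$, transverse to the flow and meeting every orbit of $\Lambda$, such that $\Lambda\cap S$ is homeomorphic to $\cP\times\T^{n-2}$,
\item $\Lambda$ is a Hausdorff limit of KAM tori $T_k$ of $H$.
\end{itemize}
If $U$ is a tubular neighborhood of a torus $T$, we say that $\Lambda\subset U$ is \emph{primary} in $U$ when the $T_k$ can be chosen homotopic to $T$ in $U$. For $n=2$, the Poincar\'e map on the energy level of a pseudo-torus is a smooth area-preserving map with a minimal pseudo-circle.

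\begin{Main}\label{A}
Let $D\subset\R^n$ be open, $h\in C^\infty(D)$ and $I_*\in D$, with $\nabla h(I_*)\ne0$ and $\det D^2h(I_*)\neq0$. Assume one of the following:
\begin{itemize}
\item $n=2$, and a vector $\xi\ne0$ orthogonal to $\nabla h(I_*)$ satisfies $D^2h(I_*)(\xi,\xi)=0$ and $D^3h(I_*)(\xi,\xi,\xi)\ne0$;
\item $n\ge3$, and $D^2h(I_*)$ takes both signs on the hyperplane $\nabla h(I_*)^\perp$.
\end{itemize}
Then $h$ has a neighborhood in $C^\infty(\T^n\times D)$ in which a generic $H$ has uncountably many pseudo-tori that are primary in $\T^n\times D$.
\end{Main}

For $n=2$ the hypotheses are Conditions (a)--(d) of \cite{KKP}. The conclusion holds generically in a full neighborhood of $h$.

Theorem~\ref{A} comes from a result which needs no nearby integrable system. Around a KAM torus, $H$ has a Birkhoff normal form $h(I)+O(|I|^3)$. The restriction of $D^2h(0)$ to $\nabla h(0)^\perp$ is the \emph{torsion} of the torus. It is definite exactly when the normal form is quasi-convex.

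\begin{Main}\label{B}
Let $M$ be any symplectic manifold of dimension at least four. For a generic $H\in C^\infty(M)$:
\begin{itemize}
\item every KAM torus, and every point of local extremum of $H$, has uncountably many pseudo-tori in each of its Hausdorff neighborhoods;
\item if the torsion of a KAM torus is not definite, these pseudo-tori can be chosen primary in any given tubular neighborhood of it.
\end{itemize}
In particular, a generic Hamiltonian on a closed symplectic manifold of dimension at least four has uncountably many pseudo-tori.
\end{Main}

Both theorems rest on the following converse to the rigidity of convex systems.

\begin{Main}\label{C}
For a KAM torus $T$ of any $H\in C^\infty(M)$ the following are equivalent.
\begin{enumerate}
\item The torsion of $T$ is not definite.
\item There are $H_k\to H$ in $C^\infty(M)$ and $H_k$-invariant Lagrangian tori $T_k$, converging to $T$ as $C^1$ submanifolds, with the following property. On a neighborhood of $T_k$ in its energy level, the flow of $H_k$ is smoothly orbit equivalent to one periodic linear flow on $\T^n\times B^{n-1}$.
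\end{enumerate}
\end{Main}

Our perturbations use cut-off functions, and we make no claim for analytic Hamiltonians, which are the setting of \cite{KKP}. The energy serves as a parameter, so we make no claim for a single generic area-preserving map either.

\subsection{Removal of the twist through averaging}
We first describe the mechanism informally. Suppose that the Poincar\'e map near a resonant circle without twist is generated by $y^3/3$, and perturb this function to
\[
y^3/3+\sigma^2y-\sigma^3W(x).
\]
Let $r$ be the inverse of $u\mapsto u+u^3/3$. The level curve of energy $\sigma^3v$ is the graph $y=\sigma r(v+W(x))$, and its period is
\[
\sigma^{-2}\int r'(v+W(x))\,dx .
\]
This is a convolution of $r'$ with the distribution of $W$, which we may choose. The function $r'$ tends to zero at both ends of the line. As a consequence, $W$ can be chosen so that the period is stationary at $v=0$ to any prescribed order.

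A cut-off then produces an essential annulus of periodic orbits, inside which every equivariant curve is invariant, however crooked it is. One more perturbation turns such a curve into a KAM curve without twist that survives, at some nearby energy, all further small perturbations. So the step can be repeated inside a Baire argument.

\section{Precise statement of results}

Let $\T=\R/\Z$. On $\T^n\times\R^n$ we use angles $\theta=(x,t)$ and actions $I=(y,\tau)$, with $\dot\theta=\partial_IH$ and $\dot I=-\partial_\theta H$. We split $x=(x_1,x')$ and $y=(y_1,y')$; primed variables are absent if $n=2$. We fix a Riemannian distance on $M$. We write $\dist$ for it and for the uniform distance between maps, and $\hd$ for the Hausdorff distance.

\begin{defi}
A \emph{KAM parametrization} for $H$ is a Lagrangian embedding $\iota:\T^n\to M$ such that $X_H\circ\iota=\rho\,d\iota(\omega)$, where $\rho$ is a positive function and $\omega=(\alpha,1)$ is Diophantine. A \emph{slide} is a map $s(\theta)=\theta+u(\theta)\omega$ with $u\in C^\infty(\T^n)$ and $1+\partial_\omega u>0$.
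\end{defi}

A slide is a diffeomorphism, its inverse is a slide, and $\iota\circ s$ is again a KAM parametrization. Let $1/\nu$ be the mean of $1/\rho$ and solve $\partial_\omega u=\nu/\rho-1$. Then $\iota\circ s^{-1}$ conjugates the linear flow of frequency $\nu\omega$ to the flow of $H$. So the images of KAM parametrizations are exactly the KAM tori.

By Weinstein's theorem, $\iota$ extends to a symplectic embedding $\Phi$ of a neighborhood of $\{I=0\}$. By the implicit function theorem,
\begin{equation}\label{red}
H\circ\Phi=E+w\cdot\big(\tau+K(x,t,y)\big),\qquad K=\alpha\cdot y+O(|y|^2),
\end{equation}
where $E$ is a constant and $w$ is a positive function.

\begin{defi}
The \emph{torsion} of $\iota$ is the symmetric matrix $Q=\int_{\T^n}\partial_y^2K(\theta,0)\,d\theta$. We call $\iota$ and its image \emph{shearless} if $Q_{11}=0$.
\end{defi}

By Lemma~\ref{torsion} below, $Q$ is well defined and agrees, up to a positive factor, with the torsion of the introduction.

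\begin{defi}
A continuous real function $c$ on an interval is \emph{$(\delta,\ell)$-crooked} if for all $a<b$ with $|c(a)-c(b)|\le\ell$ there are $a\le a'\le b'\le b$ with
\[
|c(a')-c(b)|\le\delta,\qquad |c(b')-c(a)|\le\delta .
\]
A \emph{skew map} is a map of $\T^n$ of the form
\[
g(x_1,x',t)=\big(x_1+b_1(x_1,t),\ x'+b_2(x_1,t),\ t\big),
\]
with $b_1:\T^2\to\R$ and $b_2:\T^2\to\R^{n-2}$ continuous. It is \emph{$\delta$-crooked} if its \emph{base map} $c(u)=u+b_1(u,0)$ is $(\delta,2)$-crooked on $\R$.
\end{defi}

Skew maps are closed under composition. They are homotopic to the identity, hence onto.

\begin{Main}\label{D}
There is a residual set $\cR\subset C^\infty(M)$ such that the following hold for all $H\in\cR$ and $\e,\delta>0$. All tori below are invariant for $H$ itself.
\begin{enumerate}
\item For every shearless $\iota$ there are a shearless $\iota'$ and a $\delta$-crooked skew map $g$ with $\dist(\iota',\iota\circ g)<\e$.
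\item For every KAM parametrization $\iota$ whose torsion is not definite there are a shearless $\iota'$ and $L\in GL_n(\Z)$ with $\dist(\iota',\iota\circ L)<\e$.
\item Every KAM torus and every point of local extremum is a Hausdorff limit of shearless tori.
\item For every shearless torus $T$ and every tubular neighborhood $U$ of $T$, there are uncountably many pseudo-tori $\Lambda$, primary in $U$, with $\hd(\Lambda,T)<\e$.
\end{enumerate}
\end{Main}

\section{Some history and examples}

\subsection{Earlier work}
Birkhoff's graph theorem \cite{Bir} was extended to convex systems in higher dimension by Bialy--Polterovich \cite{BP} and Arnaud \cite{Ar}, among others. For non-twist maps, Sim\'o \cite{Si} explained how meanders arise and found meanders of higher order numerically. The idea of iterating, by finding a new torus without twist in a resonance of the previous one, comes from \cite{Si} and \cite{KKP}.

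Handel \cite{Ha} constructed a smooth area-preserving diffeomorphism with a minimal pseudo-circle. Herman \cite{He} and Ch\'eritat \cite{Ch} obtained pseudo-circles as boundaries of Siegel disks. These are individual examples, built by successive conjugations in the manner of Anosov and Katok \cite{AK}. Kennedy and Yorke \cite{KY} gave a diffeomorphism of a $7$-manifold for which pseudo-circles persist under perturbation; that example is not Hamiltonian. Aperiodic invariant continua of generic area-preserving maps are studied in \cite{FL,KLN}. The closest predecessor of Theorem~\ref{B} is the theorem of Markus and Meyer \cite{MM} that generic Hamiltonians have solenoids as minimal sets. We know of no earlier result producing pseudo-circles in $C^\infty$-generic conservative systems.

Small \emph{disks} of periodic orbits can be created near homoclinic tangencies \cite{GTS} and near elliptic points \cite{GT}. Burago, Chen and Ivanov \cite{BCI} realize near-identity symplectic maps of a ball as local Poincar\'e maps of perturbed integrable systems. These results do not depend on convexity. A pseudo-circle, however, is an intersection of nested annuli, so the periodic region has to surround a whole torus at every step. Theorem~\ref{C} says when this is possible.

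We borrow several ideas. Raising the order of a degeneracy until a cut-off becomes possible is the strategy of \cite{GTS}. Prescribing an average by a loop which surrounds it is the basic step of convex integration \cite{Gr}. The equivariant crooked curves are of Handel's type, and the inverse limit arguments follow \cite{AC,Br}.

\subsection{Examples}
\begin{exa}
Let $h=I_1^2+I_2^3$, the first example of \cite{KKP}. Theorem~\ref{A} applies at every $I_*\ne0$ on the curve $4I_1^2+3I_2^3=0$.
\end{exa}
\begin{exa}
For $h=I_1^2+I_2^2-I_3^2$, Theorem~\ref{A} applies at $I_*=(1,0,0)$.
\end{exa}
\begin{exa}
For $h=I_1^2+I_2^2$, Birkhoff's theorem excludes primary pseudo-tori of nearby Hamiltonians away from $I=0$. Theorem~\ref{B} still gives pseudo-tori. They lie in resonant islands.
\end{exa}

\section{Structure of the proof}

Fix an integer $N\ge3$. We say that a property holds \emph{after a small perturbation} if it can be achieved by adding to $H$ a smooth function of arbitrarily small $C^N$ norm, supported near the torus in question. Since $N$ is arbitrary, such perturbations approximate $H$ in $C^\infty(M)$. We compose finitely many of them, always fixing the coordinates of one step before choosing the size of the next.

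\subsubsection*{Stage 1: Integrable charts}
An \emph{integrable chart} is a symplectic embedding $\Phi$ of a neighborhood of $\{I=0\}$ such that \eqref{red} holds with $K=K(y)$. Here $\alpha=\nabla K(0)$ is arbitrary. The \emph{core} of the chart is $\Phi(\cdot,0)$. The chart is \emph{shearless} if $\partial_{y_1}^2K(0)=0$, and \emph{linear} if $K=\alpha\cdot y$. If $(\alpha,1)$ is Diophantine, the core is a KAM parametrization with torsion $D^2K(0)$. Section~\ref{s.charts} constructs such charts.

\subsubsection*{Stage 2: Flattening}
This is the main step.
\begin{majthm}\label{flat}
Let $\iota$ be the core of a shearless integrable chart, and let $\e>0$. After a small perturbation there are a linear chart with core $\iota'$ and a skew diffeomorphism $g$ such that $\dist(\iota',\iota\circ g)<\e$. The image of $\iota'$ can be taken arbitrarily $C^1$-close to that of $\iota$.
\end{majthm}

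\subsubsection*{Stage 3: Folding}
A linear chart with $\alpha_1$ rational has many symmetries, and they let us fold its core.
\begin{majthm}\label{fold}
Let $\iota$ be a shearless KAM parametrization and $\e,\delta>0$. After a small perturbation there are a shearless KAM parametrization $\iota'$ and a $\delta$-crooked skew map $g$ with $\dist(\iota',\iota\circ g)<\e$.
\end{majthm}

\subsubsection*{Stage 4: Persistence}
For an open set $Z\subset C^0(\T^n,M)$, let $\cO(Z)$ be the set of Hamiltonians having a shearless KAM parametrization in $Z$.
\begin{majthm}\label{robust}
The interior of $\cO(Z)$ is dense in $\cO(Z)$.
\end{majthm}
A Baire argument then gives parts (1)--(3) of Theorem~\ref{D}.

\subsubsection*{Stage 5: The limit}
For one fixed $H\in\cR$ we apply part (1) infinitely often and identify the limit of the tori. This gives part (4).

\section{Integrable charts}\label{s.charts}

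\begin{lem}\label{torsion}
Let $\iota$ be a KAM parametrization and let $\Phi,K$ be as in \eqref{red}.
\begin{enumerate}
\item For every slide $s$, some extension of $\iota\circ s$ satisfies \eqref{red} with the same $K$.
\item The torsion does not depend on $\Phi$, and is unchanged by slides.
\item If $H\circ\Phi=h(I)+O(|I|^3)$, then $Q\eta\cdot\eta=D^2h(0)(\xi,\xi)/\partial_\tau h(0)$ for $\eta\in\R^{n-1}$ and $\xi=(\eta,-\alpha\cdot\eta)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The isotopy of slides $\theta+\lambda u(\theta)\omega$, $0\le\lambda\le1$, is generated by vector fields of the form $u_\lambda\omega$. The Hamiltonian $u_\lambda(\theta)(\tau+K)$ vanishes on $\{\tau+K=0\}$, and its vector field on $\{I=0\}$ is $u_\lambda\omega$. Its time-one map $\Psi$ therefore extends $s$ and preserves $\{\tau+K=0\}$ together with its two sides. Take $\Phi\circ\Psi$.

(2) Two extensions differ by a symplectic map fixing $\{I=0\}$ pointwise. Such a map has the form
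\[
(\theta,I)\mapsto\big(\theta+B(\theta)I+O(|I|^2),\ I-\tfrac12\partial_\theta(B(\theta)I\cdot I)+O(|I|^3)\big).
\]
It changes the quadratic part of $\tau+K$ by $-\frac12\partial_\omega(BI\cdot I)$, which has zero mean. The restriction of this quadratic part to $\omega^\perp=\{(\eta,-\alpha\cdot\eta)\}$ determines $\partial_y^2K(\theta,0)$. So $Q$ is unchanged. Invariance under slides follows from (1).

(3) Differentiate $H\circ\Phi(\theta,y,-K)=E$ twice in $y$.
\end{proof}

Given a chart and a function $V(\theta,y)$, \emph{adding $V$ to $K$} means replacing $H\circ\Phi$ by $H\circ\Phi+\chi wV$, where $\chi(I)$ is a fixed cut-off equal to $1$ near $0$. Near $\{I=0\}$ this replaces $K$ by $K+V$ in \eqref{red}. We shall often add a small linear function, to make $\alpha$ or $\alpha_1$ rational or to make $(\alpha,1)$ Diophantine. This changes neither the core nor the higher derivatives of $K$.

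We also use the following remark. A function that vanishes to order $N$ on a submanifold can be removed near that submanifold by a small perturbation. Indeed, its product with a cut-off at distance $\e$ has $C^N$ norm $O(\e)$.

\begin{lem}\label{nf}
Let $\iota$ be a KAM parametrization. After a small perturbation, which preserves $\iota$ and its torsion:
\begin{enumerate}
\item there are a slide $s$ and a symplectic extension $\Phi$ of $\iota\circ s$ with $H\circ\Phi=h(I)$;
\item $\iota$ is the core of an integrable chart.
\end{enumerate}
If the torsion of $\iota$ is not definite, then after a further small perturbation $\iota\circ L$ is the core of a shearless integrable chart for some $L\in GL_n(\Z)$.
\end{lem}
\begin{proof}
Choose $s$ so that $\iota\circ s$ linearizes the flow. The Birkhoff normal form of order $N$ gives an extension with $H\circ\Phi=h(I)+O(|I|^{N+1})$. Removing the remainder gives (1), and Lemma~\ref{torsion}(1) gives (2).

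Suppose $Q\eta\cdot\eta=0$ with $\eta\ne0$. Approximate $\eta$ by a rational vector, and add a small multiple of $|y|^2$ to $K$ so that this vector is a null vector of $D^2K(0)$. A unimodular change of $x$, with the dual change of $y$, turns its direction into the $y_1$-axis.
\end{proof}

The next lemma provides shearless tori in the convex case as well.

\begin{lem}\label{seed}
Let $T$ be a KAM torus of $H$, or a point of local extremum. After a small perturbation there is a shearless torus arbitrarily Hausdorff-close to $T$.
\end{lem}
\begin{proof}
At a local extremum, add a small quadratic form to make the Hessian definite with rationally independent frequencies. Take the Birkhoff normal form of order $N$ and remove the remainder. The system is now integrable near the point. Adding a small linear function of the actions makes one of its tori, as close to the point as we wish, a KAM torus.

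So let $T$ be a KAM torus. By Lemma~\ref{nf} we may assume that $H\circ\Phi=h(I)$ and that the torsion is definite. Choose a primitive $k\in\Z^n$ with $|k|$ large and $k\cdot\nabla h(0)/|k|$ small. Add a small linear function to get $k\cdot\nabla h(0)=0$. Make a unimodular change of angles such that $x_1=k\cdot\theta$ and the last frequency is positive. We get an integrable chart with $\partial_{y_1}K(0)=0$ and, by definiteness, $a=\partial^2_{y_1}K(0)\ne0$.

Let $W$ be an even smooth function on $\T$, equal to $x_1^2/2+x_1^4$ near $0$, with $W'>0$ on $(0,1/2)$. Add $V=a\sigma^2W(x_1)$ to $K$. The actions $y'$ are conserved, and for $y=(\sigma u,0)$ we have
\[
K+V=a\sigma^2\big(u^2/2+W(x_1)+O(\sigma)\big).
\]
The period of the contractible level curves of $u^2/2+W$ decreases for small energies and tends to infinity at the separatrix. So on some compact interval of energies its minimum is smaller than its values at both ends. The same holds for $K+V$ on $\{y'=0\}$ when $\sigma$ is small.

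Take action-angle variables for $K+V$ near these curves, with actions $(\tilde y_1,y')$. Then $K+V=\tilde K(\tilde y_1,y')$, and $|\partial_{\tilde y_1}\tilde K|$ is the inverse of the period. Hence $\partial^2_{\tilde y_1}\tilde K=0$ at the curve of minimal period. Translating the actions gives a shearless integrable chart, and we make its frequency Diophantine.

The core lies in $\{I=O(\sigma)\}$. Its projection to the angles contains $\{k\cdot\theta=0\}$, which is $1/|k|$-dense in the original $\T^n$. So the core is Hausdorff-close to $T$.
\end{proof}

\section{Flattening}

In this section $p/q$ is a rational number and $\zeta=x_1-\frac pqt$. A $1/q$-periodic function of $\zeta$ is a well defined function on $\T^n$. We say that a function is \emph{affine to order $N$} if its derivatives of orders $2,\dots,N$ vanish at the origin.

\begin{lem}\label{avg}
Suppose that
\[
H\circ\Phi=E+w\cdot\big(\tau+\tfrac pqy_1+F(\zeta,y)\big),\qquad w>0,
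\]
where $F$ is $1/q$-periodic in $\zeta$. Let $G(\zeta,e,y')$ be smooth for $(e,y')$ near $0$ and $1/q$-periodic in $\zeta$, with $F(\zeta,G,y')=e$. Suppose that the torus
\begin{equation}\label{torus}
y_1=G(\zeta,0,0),\qquad y'=0,\qquad \tau=-\tfrac pqy_1
\end{equation}
lies in the domain of $\Phi$. Let $\bar G(e,y')$ be the mean of $G$ over $\zeta$, and define $f$ near $0$ by
\[
\bar G(f(\tilde y),\tilde y')=\bar G(0,0)+\tilde y_1,\qquad f(0)=0.
\]
Then there is an integrable chart with $K=\frac pq\tilde y_1+f(\tilde y)$. Its core parametrizes \eqref{torus}, and the angle component of this parametrization is a skew diffeomorphism.
\end{lem}
\begin{proof}
Since $\partial_{y_1}F\cdot\partial_eG=1$, the derivative $\partial_eG$ has constant sign, and $f$ is well defined. Put $G_0=\bar G(0,0)$. The function $G(\zeta,f(\tilde y),\tilde y')-G_0-\tilde y_1$ has zero mean in $\zeta$, so it has a smooth $1/q$-periodic primitive $\Sigma(\zeta,\tilde y)$. The generating function $x\cdot\tilde y+t\tilde\tau+G_0\zeta+\Sigma$ gives
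\[
y_1=G(\zeta,f(\tilde y),\tilde y'),\quad y'=\tilde y',\quad \tau=\tilde\tau-\tfrac pq(y_1-\tilde y_1),\quad \tilde x=x+\partial_{\tilde y}\Sigma,\quad\tilde t=t .
\]
We have $\partial\tilde x_1/\partial x_1=\partial_eG/\partial_e\bar G>0$. So $(x,t)\mapsto(\tilde x,t)$ is a skew diffeomorphism for each $\tilde y$, and the formulas define a symplectic embedding near $\{\tilde y=0,\ \tilde\tau=0\}$. Finally, $\tau+\frac pqy_1+F=\tilde\tau+\frac pq\tilde y_1+f(\tilde y)$.
\end{proof}

If $\bar G$ is affine to order $N$, so is $f$. The same is true for their restrictions to $y'=0$.

\subsection{Flattening along a line}
Let $r_0:\R\to\R$ be the inverse of $u\mapsto u+u^3/3$, and put
\[
\Gamma_0=(r_0'',\dots,r_0^{(N)}):\R\to\R^{N-1}.
\]

\begin{lem}\label{hull}
For some $R>0$, the origin is interior to the convex hull of $\Gamma_0([-R,R])$.
\end{lem}
\begin{proof}
The function $r_0$ is odd. By its Puiseux expansion, $r_0^{(j)}(z)\sim C_jz^{1/3-j}$ as $z\to+\infty$, with $C_j\ne0$. So the derivatives $r_0^{(j)}$, $j\ge1$, are linearly independent and tend to $0$ at $\pm\infty$.

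If the origin were not interior to the convex hull of $\Gamma_0(\R)$, some non-trivial combination $\sum_{j=2}^N\lambda_jr_0^{(j)}$ would be non-negative on $\R$. Its primitive $\sum\lambda_jr_0^{(j-1)}$ would be monotone and tend to $0$ at both ends. It would thus vanish, contradicting independence. So the origin is interior to the convex hull of $\Gamma_0(\R)$, hence to that of finitely many of its points.
\end{proof}

\begin{lem}\label{line}
Theorem~\ref{flat} holds with ``linear chart'' replaced by ``integrable chart in which $K(y_1,0)$ is linear''.
\end{lem}
\begin{proof}
Adding small multiples of $y_1$ and $y_1^3$, we may assume that
\[
K(y_1,0)=\tfrac pqy_1+\tfrac a3y_1^3+O(y_1^4),\qquad a\ne0 .
\]
Add $V=a\sigma^2y_1-a\sigma^3W(\zeta)$, where $W$ is $1/q$-periodic with values in $[-R,R]$ and is chosen below. With $F=K+V-\frac pqy_1$ we have
\[
F(\zeta,\sigma u,0)=a\sigma^3\big(\Pi_\sigma(u)-W(\zeta)\big).
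\]
Here $\Pi_\sigma(u)\to u+u^3/3$ as $\sigma\to0$, with all derivatives on compact sets. For small $\sigma$, the function $\Pi_\sigma$ has an inverse $r_\sigma$ on $[-R-1,R+1]$, and $r_\sigma\to r_0$ with all derivatives. By the implicit function theorem, Lemma~\ref{avg} applies, with
\[
G(\zeta,e,0)=\sigma\,r_\sigma\big(W(\zeta)+e/(a\sigma^3)\big).
\]
Put $\Gamma_\sigma=(r_\sigma'',\dots,r_\sigma^{(N)})$. Then $\bar G(\cdot,0)$ is affine to order $N$ as soon as
\begin{equation}\label{mom}
\int_0^1\Gamma_\sigma(W(\zeta))\,d\zeta=0 .
\end{equation}

Fix a smooth $1/q$-periodic $W_0$ with range $[-R,R]$. Let $m$ run over the smooth positive $1/q$-periodic functions of mean $1$. The vectors $\int_0^1\Gamma_0(W_0)\,m\,d\zeta$ form a convex set whose closure contains $\Gamma_0([-R,R])$. By Lemma~\ref{hull} this set contains a neighborhood of $0$. Choose $m_1,\dots,m_N$ whose vectors span a simplex with $0$ in its interior.

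For small $\sigma$, some convex combination $m_\sigma$ of the $m_i$ then satisfies $\int_0^1\Gamma_\sigma(W_0)\,m_\sigma\,d\zeta=0$. Let $\psi_\sigma$ be the inverse of $\zeta\mapsto\int_0^\zeta m_\sigma$, and set $W=W_0\circ\psi_\sigma$. This $W$ is $1/q$-periodic, satisfies \eqref{mom}, and is bounded in $C^N$ uniformly in $\sigma$.

Thus $V\to0$ in $C^N$, and the torus \eqref{torus} tends to $\{I=0\}$ in $C^1$. In the new chart given by Lemma~\ref{avg}, $K(y_1,0)$ is linear up to a remainder $O(y_1^{N+1})$, which we remove.
\end{proof}

\subsection{Flattening in the remaining directions}
\begin{proof}[Proof of Theorem~\ref{flat}]
For $n=2$ this is Lemma~\ref{line}. Let $n\ge3$. Apply Lemma~\ref{line} and make the new $\alpha_1$ equal to a rational number $p/q$. Then
\[
K=\tfrac pqy_1+\alpha'\cdot y'+y'\cdot K_1(y),\qquad K_1(0)=0 .
\]
Fix a smooth $1/q$-periodic loop $\beta(\zeta)$ in $\R^{n-2}$ on which no non-zero polynomial of degree at most $N$ vanishes identically. For a tuple $a=(a_2,\dots,a_N)$ of smooth $1/q$-periodic functions put
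\[
\Theta_a(\zeta,u)=u-\chi_0(u)\sum_{j=2}^Na_j(\zeta)u^j ,
\]
where $\chi_0$ is a cut-off equal to $1$ near $0$. Add to $K$ the function
\[
V=\sigma^{2N+1}\Theta_a(\zeta,y_1/\sigma^2)+\sigma\beta(\zeta)\cdot y' .
\]
Its $C^N$ norm is $O(\sigma)$ for bounded $a$. Put $F=K+V-\frac pqy_1$ and substitute
\[
y_1=\sigma^2u,\qquad y'=\sigma^{2N}z,\qquad e=\alpha'\cdot y'+\sigma^{2N+1}v .
\]
The equation $F=e$ becomes
\[
\Theta_a(\zeta,u)+\beta(\zeta)\cdot z+\sigma^{-1}z\cdot K_1(\sigma^2u,\sigma^{2N}z)=v .
\]
The third term extends smoothly to $\sigma=0$ and vanishes there. For $(v,z)=0$ the equation has the simple root $u=0$. So it has a smooth solution $u(\zeta,v,z;\sigma,a)$ for $(v,z)$ near $0$.

Let $\mathcal J(\sigma,a)$ be the sum of the terms of degrees $2,\dots,N$ in the Taylor expansion of $\int_0^1u\,d\zeta$ at $(v,z)=0$. For $\sigma=0$ and $a=0$ we have $u=v-\beta\cdot z$. Hence $\mathcal J(0,0)=0$ and
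\[
\partial_a\mathcal J(0,0)\,a=\sum_{j=2}^N\int_0^1a_j(\zeta)\,\big(v-\beta(\zeta)\cdot z\big)^j\,d\zeta .
\]
We claim that this linear map is onto the polynomials with terms of degrees $2,\dots,N$. Let $\lambda$ be a linear form on homogeneous polynomials of degree $j$ which annihilates $(v-\beta(\zeta)\cdot z)^j$ for all $\zeta$. Then $b\mapsto\lambda((v-b\cdot z)^j)$ is a polynomial of degree at most $N$ vanishing on the loop $\beta$, so it is zero. Its coefficients are non-zero multiples of the values of $\lambda$ on the monomials. Thus $\lambda=0$, which proves the claim.

Restrict $a$ to a finite-dimensional space on which $\partial_a\mathcal J(0,0)$ is bijective. The implicit function theorem gives $a(\sigma)\to0$ with $\mathcal J(\sigma,a(\sigma))=0$.

Fix a small $\sigma>0$ and apply Lemma~\ref{avg} with $G=\sigma^2u$. Since $(v,z)$ depends linearly on $(e,y')$, the function $\bar G$ is affine to order $N$. So is the new $K$, and removing its remainder gives a linear chart. As $G(\zeta,0,0)=0$, this last step only composes the core with a skew diffeomorphism.
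\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Assume (1). Apply Lemma~\ref{nf} and Theorem~\ref{flat}, and make $\alpha$ rational in the resulting linear chart. On the level $\{\tau+\alpha\cdot y=0\}$, with coordinates $(\theta,y)$, the flow is a time change of $\dot\theta=(\alpha,1)$, $\dot y=0$. Letting $N\to\infty$ gives (2).

Conversely, suppose that the torsion is definite and that (2) holds. In Birkhoff coordinates of order two, $\partial_y^2K$ is definite near $T$. For large $k$, the torus $T_k$ is the graph of a small closed one-form, and we translate it along the fibers to $\{I=0\}$. Its energy level is then $\{\tau+K_k(x,t,y)=0\}$, with $K_k(x,t,0)=0$ and $\partial_y^2K_k$ definite.

With $t$ as time, the variational equations along $T_k$ have the form
\[
\delta\dot x=B\,\delta x+\partial_y^2K_k\,\delta y,\qquad \delta\dot y=-B^\top\delta y .
\]
So $\delta x\cdot\delta y$ is strictly monotone whenever $\delta y\ne0$. But by (2), an iterate of the return map to $\{t=0\}$ is the identity near $T_k$. This is a contradiction.
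\end{proof}

\section{Folding}

\begin{lem}\label{crook}
For all $q\ge1$ and $\delta>0$ there is a smooth $(\delta,2)$-crooked $c:\R\to\R$ with $c(u+1/q)=c(u)+1/q$.
\end{lem}
\begin{proof}
Write $*$ for concatenation of paths and a bar for reversal. Let $Z_1$ and $Z_2$ be linear paths from $0$ to $1$ and from $0$ to $2$. For $m\ge3$ put
\[
Z_m=Z_{m-1}*\overline{(1+Z_{m-2})}*(1+Z_{m-1}).
\]
This path runs from $0$ to $m$ inside $[0,m]$. Its two junctions have the values $m-1$ and $1$.

It suffices to test crookedness on \emph{tight} intervals, on which all interior values lie strictly between the two end values. Indeed, an interval with distinct end values contains a tight one with the same end values in the same order.

We show by induction that $Z_m$ is $(1,\infty)$-crooked. For $m\le2$ take $a'=b'=(a+b)/2$. Let $m\ge3$ and let $[a,b]$ be tight. If it lies in one of the three pieces, the induction hypothesis applies. Otherwise its interior contains a junction. If it contains the first, then $Z_m(b)>m-1$, so it contains the second. If it contains the second, then $Z_m(a)<1$, so it contains the first. Thus it contains both, and we take them as $a'$ and $b'$.

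Now define $z:\R\to\R$ by running through $(k+Z_m)*\overline{(k+1+Z_{m-1})}$ on $[k,k+1]$, in such a way that $z(u+1)=z(u)+1$. A tight interval whose end values differ by at most $m-1$ contains no whole piece $k+Z_m$. It therefore lies in three consecutive pieces which form a translate of $Z_{m+1}$. So $z$ is $(1,m-1)$-crooked.

Take a multiple $l>2/\delta$ of $q$, and $m=3l+1$. Then $z(lu)/l$ is $(\delta/2,3)$-crooked and commutes with the translation by $1/q$. Its convolution with a narrow bump function is the required $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fold}]
By Lemma~\ref{nf} and Theorem~\ref{flat}, after a small perturbation there is a linear chart $\Phi$ whose core $\iota_1$ is $\e/2$-close to $\iota\circ g_1$, where $g_1$ is a skew diffeomorphism. Make $\alpha_1$ equal to a rational number $p/q$.

The base map $c_1$ of $g_1$ is increasing and commutes with integer translations. So $|c_1(u)-c_1(u')|\le2$ implies $|u-u'|\le2$. By uniform continuity there is $\delta'>0$ such that $c_1\circ c$ is $(\delta,2)$-crooked whenever $c$ is $(\delta',2)$-crooked. Take $c$ from Lemma~\ref{crook} for $q$ and $\delta'$, and put $b(u)=c(u)-u$.

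With $\zeta=x_1-\frac pqt$ and $\eta>0$, consider the symplectic maps
\[
\Psi_1:(y_1,\tau)\mapsto\big(y_1+\eta b(\zeta),\ \tau-\tfrac pq\eta b(\zeta)\big),\qquad \Psi_2:x_1\mapsto x_1+y_1/\eta ,
\]
which fix the other coordinates. Both preserve $\tau+\alpha\cdot y$. Moreover,
\[
\Psi_2\circ\Psi_1(\theta,0)=\big(g_2(\theta),O(\eta)\big),\qquad g_2(\theta)=(x_1+b(\zeta),x',t).
\]
For small $\eta$, the map $\Phi\circ\Psi_2\circ\Psi_1$ is therefore a linear chart for the same Hamiltonian. Its core $\iota'$ is $\e/2$-close to $\iota_1\circ g_2$.

The skew map $g=g_1\circ g_2$ has base map $c_1\circ c$, so it is $\delta$-crooked, and $\dist(\iota',\iota\circ g)<\e$. Finally, make $(\alpha,1)$ Diophantine in the new chart. Then $\iota'$ is a KAM parametrization with zero torsion.
\end{proof}

\section{Persistence and genericity}

We use Kolmogorov's theorem in the following smooth form; see \cite{Bo,Fj}.

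\begin{kam}
Let $B\subset\R^n$ be a closed ball centered at $0$. Let $h\in C^\infty(B)$, with $\nabla h(0)$ Diophantine and $D^2h(0)$ invertible. On a neighborhood of $h$ in $C^\infty(\T^n\times B)$ there is a continuous map $H\mapsto j_H\in C^\infty(\T^n,\T^n\times B)$, with $j_h(\theta)=(\theta,0)$, such that $j_H$ is a Lagrangian embedding conjugating the linear flow of frequency $\nabla h(0)$ to the flow of $H$.
\end{kam}

The torsion of $j_H$ is continuous in $H$. Indeed, if $j_H=(\psi,\beta)$, it can be computed with the extension $(\theta,I)\mapsto(\psi(\theta),\beta(\theta)+D\psi(\theta)^{-\top}I)$.

\begin{lem}\label{ivt}
Let $\nabla h(0)=\nu\omega$, with $\nu>0$ and $\omega=(\alpha,1)$ Diophantine. Put $A=D^2h(0)$ and $\xi=(1,0,\dots,0,-\alpha_1)$. Assume
\begin{equation}\label{T}
\det A\ne0,\qquad A\xi\cdot\xi=0,\qquad D^3h(0)(A^{-1}\omega,\xi,\xi)\ne0 .
\end{equation}
Then every $H$ sufficiently $C^\infty$-close to $h$ has a shearless KAM parametrization with direction $\omega$. It is as close to $\theta\mapsto(\theta,0)$ as we wish if $H$ is close enough to $h$.
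\end{lem}
\begin{proof}
For $\lambda$ near $1$, the embedding $j_{H/\lambda}$ is a KAM parametrization for $H$ with frequency $\lambda\nu\omega$. Let $\kappa(H,\lambda)$ be the entry $Q_{11}$ of its torsion. This is a continuous function.

For $H=h$ the actions are constant on this torus. So, up to a translation of the angles, $j_{h/\lambda}(\theta)=(\theta,I(\lambda))$ with $\nabla h(I(\lambda))=\lambda\nu\omega$. By Lemma~\ref{torsion}(3),
\[
\kappa(h,\lambda)=D^2h(I(\lambda))(\xi,\xi)/(\lambda\nu).
\]
Since $I'(1)=\nu A^{-1}\omega$, condition \eqref{T} says that $\kappa(h,\cdot)$ has a simple zero at $1$. Fix $\lambda_-<1<\lambda_+$ close to $1$. For $H$ near $h$, the numbers $\kappa(H,\lambda_\pm)$ have opposite signs. Hence $\kappa(H,\cdot)$ vanishes between $\lambda_-$ and $\lambda_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{robust}]
Let $\iota\in Z$ be shearless for $H$. By Lemma~\ref{nf}, after a small perturbation $H\circ\Phi=h(I)$, where $\Phi$ extends $\iota\circ s$ for a slide $s$. By Lemma~\ref{torsion}, $A\xi\cdot\xi=0$.

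The linear space of symmetric matrices satisfying this equation contains invertible ones, and so they are dense in it. Adding small quadratic and cubic terms to $h$, we obtain \eqref{T}. By Lemma~\ref{ivt}, every nearby Hamiltonian has a shearless parametrization $j$ with direction $\omega$ close to $\iota\circ s$. Then $j\circ s^{-1}$ is shearless and lies in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}, parts \textup{(1)--(3)}]
Choose a dense sequence $(\phi_i)$ in $C^0(\T^n,M)$, and a dense sequence $(C_i)$ in the space of non-empty compact subsets of $M$. For all $i$ and all rational $\e,\delta>0$, consider the open sets
\begin{align*}
Z^{(1)}&=\{\iota':\ \dist(\iota',\phi_i\circ g)<\e\text{ for some $\delta$-crooked skew map }g\},\\
Z^{(2)}&=\{\iota':\ \dist(\iota',\phi_i\circ L)<\e\text{ for some }L\in GL_n(\Z)\},\\
Z^{(3)}&=\{\iota':\ \hd(\iota'(\T^n),C_i)<\e\}.
\end{align*}
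Let $\cR$ be the complement of the union of the boundaries of $\inte\cO(Z)$, where $Z$ runs over this countable family. The boundary of an open set is nowhere dense, so $\cR$ is residual. By Theorem~\ref{robust}, for each $Z$ in the family,
\begin{equation}\label{baire}
H\in\cR\cap\overline{\cO(Z)}\quad\Longrightarrow\quad H\in\cO(Z).
\end{equation}

Let $H\in\cR$, let $\iota$ be shearless, and let $\e,\delta>0$ be rational. Choose $i$ with $\dist(\phi_i,\iota)<\e$. By Theorem~\ref{fold}, $H\in\overline{\cO(Z^{(1)})}$. By \eqref{baire}, $H$ itself has a shearless $\iota'$ with $\dist(\iota',\phi_i\circ g)<\e$ for a $\delta$-crooked $g$. Then $\dist(\iota',\iota\circ g)<2\e$, which proves (1).

Part (2) follows in the same way from the last assertion of Lemma~\ref{nf}, using $Z^{(2)}$. Part (3) follows from Lemma~\ref{seed}, using $Z^{(3)}$.
\end{proof}

\section{Passing to the limit}

Let $c_k:\R\to\R$, $k\ge1$, be lifts of circle maps of degree one, and denote the circle maps by the same letters. Their inverse limit is
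\[
P=\{(u_k)\in\T^{\mathbb N}:\ u_k=c_k(u_{k+1})\},
\]
with projections $\pi_k$. Put $c_{j,k}=c_j\circ\dots\circ c_{k-1}$, so that $c_{k,k}$ is the identity.

\begin{lem}\label{pc}
Suppose that each $c_k$ is $(\delta_k,2)$-crooked, where
\begin{equation}\label{delta}
|u-u'|\le\delta_k\ \Longrightarrow\ |c_{j,k}(u)-c_{j,k}(u')|<1/k\quad\text{for all }j\le k .
\end{equation}
Then $P$ is homeomorphic to the pseudo-circle.
\end{lem}
\begin{proof}
The continuum $P$ is circle-like. It is not chainable, since $\check H^1(P)=\Z$. It is planar, since an inverse limit of circles with bonding maps of degree one embeds in the plane \cite{Bi62}. By the uniqueness theorem \cite{Fe}, it remains to show that $P$ is hereditarily indecomposable.

Suppose that two subcontinua $A,B$ intersect, and that $a\in A\setminus B$ and $b\in B\setminus A$. By compactness, $a_j\notin\pi_jB$ and $b_j\notin\pi_jA$ for some $j$. Take $k\ge j$ with $1/k$ less than both corresponding distances. By \eqref{delta}, $a_k$ is at distance more than $\delta_k$ from $\pi_kB$, and $b_k$ is at distance more than $\delta_k$ from $\pi_kA$.

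The sets $\pi_{k+1}A$ and $\pi_{k+1}B$ are intersecting proper arcs. Lift them to intersecting intervals $J_A$ and $J_B$. Let $\tilde a\in J_A$ and $\tilde b\in J_B$ be the lifts of $a_{k+1}$ and $b_{k+1}$. By symmetry we may assume $\tilde a<\tilde b$.

The intervals $c_k(J_A)$ and $c_k(J_B)$ intersect and project to proper arcs, so $|c_k(\tilde a)-c_k(\tilde b)|<2$. Crookedness gives $\tilde a\le a'\le b'\le\tilde b$, with $c_k(a')$ within $\delta_k$ of $c_k(\tilde b)$ and $c_k(b')$ within $\delta_k$ of $c_k(\tilde a)$. Hence $a'\notin J_A$ and $b'\notin J_B$. But $[\tilde a,\tilde b]\subset J_A\cup J_B$. So $a'\in J_B$, and then $b'\in[a',\tilde b]\subset J_B$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}, part \textup{(4)}]
Let $H\in\cR$ and let $\iota_1$ be a shearless parametrization of $T$. Let $\Lambda_1,\Lambda_2,\dots$ be any sequence of non-empty compact subsets of $M$, none of which is a torus. A pseudo-torus is not locally connected, so it is not a torus. It therefore suffices to construct a pseudo-torus as in (4) which differs from every $\Lambda_k$.

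\emph{The section.} Extend $t\circ\iota_1^{-1}$ to a smooth $\T$-valued function $\mathsf t$ near $T$. On a compact neighborhood $U_0\subset U$ of $T$, the derivative of $\mathsf t$ along the flow is bounded below by a positive constant. Put $S=\{\mathsf t=0\}$. Call a parametrization $\iota$ \emph{normalized} if its image lies in the interior of $U_0$ and $\mathsf t\circ\iota=t$.

We claim that if $\iota$ is normalized, then $\iota'$ in part (1) can be taken normalized. Let $\omega'$ be the direction of $\iota'$. Since $g$ preserves $t$, the function $u=\mathsf t\circ\iota'-t$ is real-valued and of size $O(\e)$. Also $1+\partial_{\omega'}u=\partial_{\omega'}(\mathsf t\circ\iota')>0$. So $s=\mathrm{id}+u\omega'$ is a slide, and $\iota'\circ s^{-1}$ is normalized and shearless. The points $\iota'(\theta)$ and $\iota'(s^{-1}\theta)$ are joined by an orbit segment along which $\mathsf t$ changes by $u(\theta)$. Their distance is thus $O(\e)$, with a constant depending only on $H$, $\mathsf t$ and $U_0$. This proves the claim.

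\emph{The sequence of tori.} We construct normalized shearless $\iota_k$ and $\delta_k$-crooked skew maps $g_k$ with
\begin{equation}\label{step}
\dist(\iota_{k+1},\iota_k\circ g_k)<\e_k .
\end{equation}
Let $T_k$ be the image of $\iota_k$, let $c_k$ be the base map of $g_k$, and put $g_{j,k}=g_j\circ\dots\circ g_{k-1}$. Fix a dense sequence $(\varphi_i)$ in $C^0(U_0)$.

Suppose that $\iota_k$ and $g_1,\dots,g_{k-1}$ are known. Choose $\delta_k$ satisfying \eqref{delta}. The flow on $T_k$ is minimal and uniquely ergodic. So there is $L_k$ such that each orbit segment of duration $L_k$ in $T_k$ passes within $1/k$ of every point of $T_k$, and the averages of $\varphi_1,\dots,\varphi_k$ along it are within $1/k$ of their means on $T_k$. Choose $\e_k$ so small that:
\begin{enumerate}
\item[(a)] $\e_k\le\e_{k-1}/2$ if $k>1$, and $2\e_k<\hd(T_k,\Lambda_k)$;
\item[(b)] if $\dist(\iota_k(\theta),\iota_k(\theta'))\le4\e_k$, then $g_{j,k}(\theta)$ and $g_{j,k}(\theta')$ are $1/k$-close for all $j\le k$;
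\item[(c)] the two properties of $L_k$ hold, with $2/k$ in place of $1/k$, for all segments starting within $2\e_k$ of $T_k$.
\end{enumerate}
We also require that $2\e_1<\e$, that the closed $2\e_1$-neighborhood of $T$ lie in the interior of $U_0$, and that $\e_1$-close maps into this neighborhood be homotopic in $U$. Now part (1) gives $\iota_{k+1}$ and $g_k$.

\emph{The dynamics of the limit.} Since $g_k$ is onto, \eqref{step} gives $\hd(T_{k+1},T_k)<\e_k$. So $T_k$ converges to a compact invariant set $\Lambda$, with $\hd(\Lambda,T_k)\le2\e_k$. By (a), $\Lambda\neq\Lambda_k$ for all $k$. By (c), every orbit in $\Lambda$ is dense in $\Lambda$, and any two invariant probability measures on $\Lambda$ agree on every $\varphi_i$. Each $g_k$ is homotopic to the identity, so each $T_k$ is homotopic to $T$ in $U$. Every orbit of $\Lambda$ crosses $S$ transversally.

\emph{The topology of the section.} Put $\gamma_k(x)=\iota_k(x,0)$. Since $\iota_k$ is normalized, $\gamma_k$ parametrizes $T_k\cap S$. The restriction of $g_k$ to $\{t=0\}=\T\times\T^{n-2}$ has the form
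\[
(u,v)\mapsto(c_k(u),v+w_k(u)),
\]
and it is onto. Let $Y$ be the inverse limit of these maps. The map
\[
Y\to P\times\T^{n-2},\qquad (u_k,v_k)_k\mapsto\big((u_k)_k,v_1\big)
\]
is continuous. It is bijective, because $v_{k+1}=v_k-w_k(u_{k+1})$. By Lemma~\ref{pc}, $Y$ is homeomorphic to $\cP\times\T^{n-2}$.

For $z=(z_k)\in Y$ put $\gamma(z)=\lim\gamma_k(z_k)$. By \eqref{step} the limit is uniform, and $\dist(\gamma(z),\gamma_k(z_k))\le2\e_k$. If $\gamma(z)=\gamma(z')$, then (b) shows that $z_j$ and $z'_j$ are $1/k$-close for all $k\ge j$, so $z=z'$. Thus $\gamma$ is an embedding.

The projections of $Y$ are onto, so $\gamma(Y)$ is the Hausdorff limit of $T_k\cap S$. In particular $\gamma(Y)\subset\Lambda\cap S$. Conversely, a point of $\Lambda\cap S$ is a limit of points of $T_k$. These reach $S$ along the flow in times tending to zero, so the point lies in $\gamma(Y)$. Hence $\Lambda\cap S$ is homeomorphic to $\cP\times\T^{n-2}$, and $\Lambda$ is a pseudo-torus, primary in $U$.
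\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The first assertion follows from parts (3) and (4) of Theorem~\ref{D}. The second follows from parts (2) and (4), since for small $\e$ the map $\iota'$ in (2) is homotopic to $\iota\circ L$ in the given neighborhood. On a closed manifold every $H$ has a minimum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{B}, it suffices to show that every $H$ near $h$ has a KAM torus, close to a flat torus, whose torsion is not definite.

Let $n\ge3$. The hypotheses are open in $I_*$, and $\nabla h$ is a local diffeomorphism. So we may assume that $\nabla h(I_*)$ is Diophantine. The KAM Theorem gives a torus whose torsion, by continuity, still takes both signs.

Let $n=2$. Let $J$ be the rotation by $\pi/2$, and put
\[
\xi(I)=J\nabla h(I),\qquad A(I)=D^2h(I),\qquad \mu(I)=A\xi\cdot\xi .
\]
We have
\[
\partial_\xi\mu=D^3h(\xi,\xi,\xi)+2A\xi\cdot JA\xi=D^3h(\xi,\xi,\xi)\ne0
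\]
near $I_*$. So $\{\mu=0\}$ is a curve through $I_*$ transverse to $\xi$. On this curve $A\xi$ is a non-zero multiple of $\nabla h$, that is, $A^{-1}\nabla h$ is parallel to $\xi$.

Let $v\ne0$ be tangent to the curve. The derivative of the direction of $\nabla h$ along $v$ is a non-zero multiple of $Av\cdot\xi=v\cdot A\xi$, which does not vanish. Hence the curve contains points arbitrarily close to $I_*$ at which $\nabla h$ is Diophantine. At such a point \eqref{T} holds, after changing the signs of $t$ and $\tau$ if necessary. By Lemma~\ref{ivt}, every $H$ near $h$ has a shearless torus close to the corresponding flat torus.
\end{proof}

\end{document}
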